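\documentclass[11pt]{amsart}
\usepackage{amssymb,amsthm}

\newcommand{\R}{{\mathbb R}}
\newcommand{\Z}{{\mathbb Z}}
\newcommand{\N}{{\mathbb N}}
\newcommand{\T}{{\mathbb T}}
\newcommand{\U}{{\mathcal U}}
\newcommand{\eps}{\varepsilon}
\renewcommand{\Re}{\operatorname{Re}}
\renewcommand{\Im}{\operatorname{Im}}
\DeclareMathOperator{\osc}{osc}
\DeclareMathOperator{\Var}{Var}
\DeclareMathOperator{\dist}{dist}

\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{prop}[theorem]{Proposition}
\theoremstyle{definition}
\newtheorem{remark}[theorem]{Remark}
\allowdisplaybreaks \numberwithin{equation}{section}

\begin{document}

\title[The Christ--Kiselev Stability Problem]{The Christ--Kiselev Stability Problem for Integrable Hamiltonian Systems}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
We show that a nondegenerate integrable Hamiltonian system with $d$ degrees of freedom is almost everywhere stable under time-dependent perturbations whose size obeys $\int_0^\infty (1+t)^\gamma \eps(t)^2\,dt<\infty$. If $\gamma>\frac12$, the actions converge along almost every confined orbit. If $\gamma\in(2,3]$, the invariant tori persist asymptotically, apart from a set of actions of Hausdorff dimension at most $d+2-\gamma$. Neither threshold can be lowered, and the dimension bound is attained. In particular, decay like $t^{-\delta}$ guarantees almost everywhere convergence of the actions precisely when $\delta>\frac34$, and no $L^p$ condition with $p>1$ does. For such systems this answers a question raised by Christ and Kiselev in 2001.
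\end{abstract}

\maketitle

\section{Introduction}

This paper deals with completely integrable systems under forces that die out, but possibly too slowly to be integrable in time. For linear systems much is known, because the subject is then part of the spectral theory of Schr\"odinger operators. The equation $-u''+V(t)u=k^2u$ describes a perturbed harmonic oscillator. The amplitudes of its solutions converge for almost every frequency $k$ if $V(t)=O(t^{-\delta})$ with $\delta>\frac12$ \cite{CK98,R98}, or if $V\in L^p$ with $1\le p<2$ \cite{CK01}. Among the open problems in their lecture notes \cite{CKnotes}, Christ and Kiselev interpret these theorems as stability statements and ask whether other completely integrable systems are stable in the same sense. We answer this question for systems whose frequencies depend nondegenerately on the actions. The answer is positive for power decay, with a different critical exponent, and negative for $L^p$.

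We begin with the setting. Let $\U\subset\R^d$ be open, $\T=\R/2\pi\Z$, $h\in C^2(\U)$, and $\omega=\nabla h$. The Hamiltonian $h(I)+f(I,\theta,t)$ on $\U\times\T^d$ generates the equations
\begin{equation}\label{e.ham}
\dot I=-\partial_\theta f(I,\theta,t),\qquad \dot\theta=\omega(I)+\partial_I f(I,\theta,t).
\end{equation}
The perturbation $f$ is real, of class $C^{d+4}$ in $(I,\theta)$, and merely measurable in $t\ge0$. Its size is described by a function $\eps(t)$ such that
\begin{equation}\label{e.size}
\|f(\cdot,\cdot,t)\|_{C^{d+4}(Q\times\T^d)}\le C_Q\,\eps(t)\quad\text{for every compact }Q\subset\U.
\end{equation}
Our decay assumption is
\begin{equation}\label{e.decay}
\int_0^\infty(1+t)^\gamma\eps(t)^2\,dt<\infty.
\end{equation}
A pointwise bound $\eps(t)\le C(1+t)^{-\delta}$ gives \eqref{e.decay} for every $\gamma<2\delta-1$.

Solutions of \eqref{e.ham} are determined by their value at one time, and by Liouville's theorem the flow preserves Lebesgue measure. ``Almost every orbit'' refers to this measure on the states at any fixed time. We call an orbit \emph{confined} if it exists for all later times and $I(t)$ stays in a compact subset of $\U$.

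\begin{theorem}\label{t.main}
Suppose that $\det h''\neq0$ almost everywhere and that \eqref{e.decay} holds with $\gamma>\frac12$.
\begin{itemize}
\item[{\rm (i)}] For almost every confined orbit, the limit $I_\infty=\lim_{t\to\infty}I(t)$ exists, and $|I(t)-I_\infty|=O(t^{-\kappa})$ for every $\kappa<\min\{\frac\gamma2,\frac{2\gamma-1}3\}$.
\item[{\rm (ii)}] For every compact $Q\subset\U$, the set of states in $Q\times\T^d$ at time $T$ whose orbit is not confined has measure tending to zero as $T\to\infty$.
\end{itemize}
\end{theorem}

This covers pointwise decay with $\delta>\frac34$. The exponent is optimal already for a particle in a wave,
\begin{equation}\label{e.wave}
\ddot\theta=\Im\big(a(t)e^{i\theta}\big),
\end{equation}
which corresponds to $\U=\R$, $h=\frac12I^2$, $f=\Re(a(t)e^{i\theta})$, and $\eps=|a|$.

\begin{theorem}\label{t.sharp}
For every $\eps_0>0$ there is a smooth function $a$ with $|a(t)|\le\eps_0(1+t)^{-3/4}$ such that $I=\dot\theta$ is unbounded for almost every solution of \eqref{e.wave}. The same conclusion holds for a suitable smooth $a$ that lies in $L^p$ for every $p>1$.
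\end{theorem}

With faster decay one can also control the angles. We say that the torus $\{I_*\}\times\T^d$ \emph{persists} if for every $\theta_*\in\T^d$ there is exactly one orbit, defined for large $t$, with
\begin{equation}\label{e.asym}
I(t)\to I_*,\qquad \theta(t)-t\,\omega(I_*)\to\theta_*\qquad(t\to\infty).
\end{equation}

\begin{theorem}\label{t.tori}
Suppose that $\det h''\ne0$ on $\U$ and that \eqref{e.decay} holds with $\gamma\in(2,3]$. Then there is a set $S\subset\U$ of Hausdorff dimension at most $d+2-\gamma$ such that the torus $\{I_*\}\times\T^d$ persists for every $I_*\in\U\setminus S$. Almost every confined orbit obeys \eqref{e.asym} with some $I_*\in\U\setminus S$ and some $\theta_*$.
\end{theorem}

\begin{theorem}\label{t.torisharp}
For every $\gamma\in(2,3)$ there is a smooth $a$, with $\eps=|a|$ obeying \eqref{e.decay}, such that the tori of \eqref{e.wave} fail to persist for a set of $I_*$ of Hausdorff dimension $3-\gamma$. There is also a smooth $a$, obeying \eqref{e.decay} for all $\gamma<2$, such that no torus with $|I_*|\le1$ persists.
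\end{theorem}

Adding $d-1$ free rotators to \eqref{e.wave} gives the corresponding examples for every $d$.

\begin{remark}
(a) Two regimes were understood before. If $\eps\in L^1$, as is the case for $\gamma>1$, the actions clearly converge along every confined orbit. If $t\eps(t)\in L^1$, as is the case for $\gamma>3$, one can construct orbits asymptotic to any given torus. Theorems of this kind were proved by Fortunati--Wiggins \cite{FW} and Canadell--de la Llave \cite{CL} for exponential decay, and by Scarcella \cite{Sc1,Sc2} for polynomial decay. Slower decay has been studied for perturbations of a prescribed oscillatory form; see, for example, \cite{Su}. We know of no earlier result for general perturbations beyond these two integrability conditions. In terms of $\delta$, our theorems lower the respective thresholds from $1$ to $\frac34$ and from $2$ to $\frac32$.

(b) Our approach comes from Remling \cite{R98,R00} and from the proof of Simon's Hausdorff dimension conjecture by Damanik, Guo and Ong \cite{DGO}; see also \cite{CK01b}. There one estimates a linear oscillatory sum, the WKB transform, in $L^2$ of a H\"older continuous measure on the frequencies. One then passes to the true Pr\"ufer radius by summing by parts and subdividing repeatedly. We follow this plan with action-angle variables in place of Pr\"ufer variables. Theorem~\ref{t.wkb} is our counterpart of the norm estimates in \cite[Section~3]{DGO}.

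(c) The new difficulty is that the frequency is no longer a parameter. It moves with the orbit, and the orbit can lock onto a resonance. We therefore restart the linear estimate on each piece of the subdivision, at the current value of the action. Liouville's theorem makes this possible, much as in the averaging theorem of Anosov \cite{An}. For a force of size $\eps$, the pieces have length about $\eps^{-2/3}$, and the action typically changes by at most a multiple of $\eps^{2/3}$ on each. This gives a drift of at most $\eps^{4/3}$ per unit time and explains the exponent $\frac34$. The time scale $\eps^{-2/3}$ is familiar from Dupree's heuristic theory of resonance broadening \cite{Du}. The orbits that realize the maximal drift are Chirikov's accelerator modes \cite{Ch}.

(d) The proof also gives a finite-time statement. Under a perturbation of small size $\eps$ with arbitrary time dependence, most orbits keep their actions nearly constant for times $o(\eps^{-4/3})$; see Theorem~\ref{t.osc}. A version of Theorem~\ref{t.main} for adiabatic invariants is given in Remark~\ref{r.adiabatic}.

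(e) We do not decide what happens under \eqref{e.decay} at the endpoints $\gamma=\frac12$ and $\gamma=2$.
\end{remark}

In Section~\ref{sec.2} we localize the problem and compare the motion of the action with a WKB transform, whose norm is estimated in Section~\ref{sec.3}. Section~\ref{sec.4} contains the subdivision argument, and Section~\ref{sec.5} constructs orbits with prescribed asymptotics. The building block for Theorem~\ref{t.sharp} is supplied in Section~\ref{sec.6}. The four theorems are then deduced in Section~\ref{sec.7}.

\section{Action-Angle Variables}\label{sec.2}

Call a closed ball $B\subset\U$ of radius at most $1$ \emph{admissible} if $\omega$ is bi-Lipschitz on $B$. Every point with $\det h''\ne0$ is the center of an admissible ball. We write $sB$ for the concentric ball with $s$ times the radius.

Fix an admissible $B$. Multiply $f$ by a smooth function of $I$ that equals $1$ on $\frac12B$ and is supported in the interior of $B$. The resulting \emph{localized system} has a global measure-preserving flow on $X=B\times\T^d$. Its orbits are orbits of \eqref{e.ham} as long as $I(t)\in\frac12B$. In Sections~\ref{sec.2}--\ref{sec.5} we work with the localized system and again write $f$ for its perturbation. The notation $\lesssim$ hides constants that do not depend on the orbit, the time interval, or the Fourier index.

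Extend $f$ by zero to a cube of side $2\pi$ that contains $B$, and expand it in both variables:
\begin{equation}\label{e.fourier}
f(I,\theta,t)=\sum_{n=(k,l)\in\Z^d\times\Z^d}c_n(t)\,e^{i(k\cdot\theta+l\cdot I)}.
\end{equation}
Put $\langle n\rangle=1+|n|$. By \eqref{e.size}, Parseval's identity, and the Cauchy--Schwarz inequality,
\begin{equation}\label{e.coeff}
\sum_n\langle n\rangle^{2d+8}|c_n(t)|^2\lesssim\eps(t)^2,\qquad \sum_n\langle n\rangle^{3}|c_n(t)|\lesssim\eps(t).
\end{equation}
For a compact time interval $J$, define
\[
G_{n,J}(\xi)=\sup_{J'\subset J}\Big|\int_{J'}c_n(t)e^{i\xi t}\,dt\Big|,\qquad
M_J(I)=\sum_{n=(k,l),\ k\ne0}\langle n\rangle^3\,G_{n,J}\big(k\cdot\omega(I)\big),
\]
where $J'$ runs over subintervals. We call $M_J$ the \emph{maximal WKB transform} of $f$. It is continuous on $B$, subadditive in $J$, and bounded by a constant times $\int_J\eps$. Integration by parts shows that, for absolutely continuous $w$ and $J'\subset J$,
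\begin{equation}\label{e.parts}
\Big|\int_{J'}c_n(t)e^{i\xi t}w(t)\,dt\Big|\le G_{n,J}(\xi)\Big(\sup_J|w|+\Var_J w\Big).
\end{equation}

For a given orbit, let $\osc_JI=\sup_{t,t'\in J}|I(t)-I(t')|$.

\begin{lemma}\label{l.window}
There is a constant $C_0$ with the following property. If $J=[t_0,t_1]$ and $\int_J\eps\le1$, then for every orbit and every $I_*\in B$,
\begin{equation}\label{e.window}
\osc_JI\le C_0\,M_J(I_*)\Big(1+|J|\sup_J|I-I_*|\Big).
\end{equation}
In particular,
\begin{equation}\label{e.window2}
2C_0|J|\,M_J(I(t_0))\le1\quad\Longrightarrow\quad\osc_JI\le2C_0\,M_J(I(t_0)).
\end{equation}
\end{lemma}

\begin{proof}
Lift $\theta$ to $\R^d$ and put $z(t)=(\theta(t)-t\omega(I_*),I(t))$. By \eqref{e.ham}, $|\dot z|\lesssim\eps+|I-I_*|$. The increment of $I$ over $J'\subset J$ equals
\[
-i\sum_{n=(k,l)}k\int_{J'}c_n(t)\,e^{it\,k\cdot\omega(I_*)}\,e^{in\cdot z(t)}\,dt,
\]
and the terms with $k=0$ vanish. Since $\Var_Je^{in\cdot z}\lesssim|n|(1+|J|\sup_J|I-I_*|)$, \eqref{e.window} follows from \eqref{e.parts}. For \eqref{e.window2}, take $I_*=I(t_0)$, note that $\sup_J|I-I_*|\le\osc_JI$, and absorb the second term into the left-hand side.
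\end{proof}

\section{Norm Estimates for the Maximal WKB Transform}\label{sec.3}

We call a finite Borel measure $\nu$ on $B$ \emph{$D$-dimensional} if each ball of radius $\rho$ has measure at most $C\rho^D$. Lebesgue measure is $d$-dimensional.

\begin{theorem}\label{t.wkb}
Let $\nu$ be $D$-dimensional with $d-1<D\le d$. Then for every compact interval $J$,
\begin{equation}\label{e.wkb}
\int_BM_J(I)^2\,d\nu(I)\lesssim|J|^{d-D}\int_J\eps(t)^2\,dt.
\end{equation}
\end{theorem}

\begin{proof}
Write $T=|J|$ and fix $n=(k,l)$ with $k\ne0$. The Carleson--Hunt theorem \cite{Ca,Hu}, in its form for the real line \cite{KT}, states that the maximal partial Fourier integral is bounded on $L^2(\R)$. That is,
\begin{equation}\label{e.carleson}
\int_\R G_{n,J}(\xi)^2\,d\xi\lesssim\int_J|c_n(t)|^2\,dt.
\end{equation}

To pass to $\nu$ we use the standard fact that a band-limited function is essentially constant on the dual scale. Choose a Schwartz function $\psi$ with $\int\psi(\zeta)e^{-i\zeta u}\,d\zeta=1$ for $|u|\le1$, and put $\psi_T(\zeta)=T\psi(T\zeta)$. For $t,t_0\in J$,
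\[
e^{i\xi t}=\int\psi_T(\zeta)\,e^{i\zeta t_0}\,e^{i(\xi-\zeta)t}\,d\zeta.
\]
Hence $G_{n,J}\le|\psi_T|*G_{n,J}$, and by the Cauchy--Schwarz inequality,
\begin{equation}\label{e.locconst}
G_{n,J}^2\lesssim|\psi_T|*G_{n,J}^2.
\end{equation}

Let $\nu_k$ be the image of $\nu$ under $I\mapsto k\cdot\omega(I)$. We claim that an interval of length $\rho$ has $\nu_k$-measure $\lesssim\rho^{D-d+1}$, uniformly in $k$. This is clear for $\rho\ge1$. For $\rho<1$, the frequencies $w\in\omega(B)$ with $k\cdot w$ in the interval lie in a slab of width $\rho/|k|\le\rho$. They are therefore covered by $O(\rho^{1-d})$ balls of radius $\rho$. The preimage in $B$ of each ball has diameter $\lesssim\rho$, and the claim follows.

Cutting $\R$ into intervals of length $1/T$, we obtain
\[
\sup_\zeta\int|\psi_T(\xi-\zeta)|\,d\nu_k(\xi)\lesssim T\cdot T^{-(D-d+1)}=T^{d-D}.
\]
Together with \eqref{e.carleson} and \eqref{e.locconst}, this gives
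\[
\int_BG_{n,J}(k\cdot\omega(I))^2\,d\nu(I)\lesssim T^{d-D}\int_J|c_n(t)|^2\,dt.
\]
Finally, $\sum_n\langle n\rangle^{-2d-2}<\infty$, so that $M_J^2\lesssim\sum_{k\neq0,\,l}\langle n\rangle^{2d+8}G_{n,J}(k\cdot\omega)^2$. Now integrate and use \eqref{e.coeff}.
\end{proof}

\section{The Subdivision Procedure}\label{sec.4}

This section is devoted to the following estimate for the nonlinear flow. Integrals over $X$ are taken with respect to Lebesgue measure on the initial conditions, and we write $m(J)=\int_J\eps^2$.

\begin{theorem}\label{t.osc}
For every compact interval $J\subset[0,\infty)$,
\begin{equation}\label{e.osc}
\int_X\osc_JI\ \lesssim\ m(J)^{1/2}+|J|^{1/3}m(J)^{2/3}.
\end{equation}
The constant depends only on $h$, $B$, and the constant $C_B$ in \eqref{e.size}.
\end{theorem}

For constant $\eps$ and $|J|=T$, the right-hand side is $\eps T^{1/2}+\eps^{4/3}T$. We first prove a bound that is efficient on short intervals.

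\begin{lemma}\label{l.bisect}
If $\int_J\eps\le1$, then $\int_X\osc_JI\lesssim m(J)^{1/2}+|J|\,m(J)$.
\end{lemma}

\begin{proof}
Let $\mathcal D$ consist of $J$ and all intervals obtained from it by repeated bisection. For $K\in\mathcal D$ with left endpoint $t_K$, put $Y_K=M_K(I(t_K))$. This is a function of the orbit. Since the flow preserves Lebesgue measure on $X$, Theorem~\ref{t.wkb} with $D=d$ gives
\begin{equation}\label{e.restart}
\int_XY_K^2=(2\pi)^d\int_BM_K(I)^2\,dI\lesssim m(K).
\end{equation}

Fix an orbit, and call $K$ \emph{resonant} if $2C_0|K|Y_K>1$. Starting from $J$, bisect every resonant interval that occurs. As $Y_K\lesssim1$, short intervals are never resonant. The procedure therefore ends with a finite partition of $J$ into nonresonant intervals.

If $J$ itself is nonresonant, then $\osc_JI\le2C_0Y_J$ by \eqref{e.window2}. Otherwise, each member $K'$ of the partition is one half of a resonant interval $K$. Then \eqref{e.window2} gives
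\[
\osc_{K'}I\le2C_0Y_{K'}\le\frac1{|K'|}=\frac2{|K|}\le8C_0^2\,|K|\,Y_K^2.
\]
In both cases,
\[
\osc_JI\lesssim Y_J+\sum_{K\in\mathcal D}|K|\,Y_K^2.
\]
Integrate over $X$ and use \eqref{e.restart}. The $i$-th generation of $\mathcal D$ contributes $2^{-i}|J|\,m(J)$ to $\sum_K|K|\,m(K)$, so the lemma follows.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{t.osc}]
Write $T=|J|$ and $m=m(J)$. We may assume $m>0$. Since $\osc_JI\le2$, we may also assume $T^{1/3}m^{2/3}\le1$. Cut $J$ into $N=\lceil(T^2m)^{1/3}\rceil$ intervals $K_1,\dots,K_N$ of equal length. Then
\[
\frac{Tm}N\le T^{1/3}m^{2/3},\qquad (Nm)^{1/2}\le m^{1/2}+T^{1/3}m^{2/3}.
\]
In particular, $\int_{K_i}\eps\le(Tm/N)^{1/2}\le1$. By Lemma~\ref{l.bisect} and the Cauchy--Schwarz inequality,
\[
\int_X\osc_JI\lesssim\sum_{i=1}^N\Big(m(K_i)^{1/2}+\frac TN\,m(K_i)\Big)\le(Nm)^{1/2}+\frac{Tm}N,
\]
which proves \eqref{e.osc}.
\end{proof}

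From now on, $J_j=[2^j,2^{j+1}]$ for $j\ge0$.

\begin{prop}\label{p.local}
Assume \eqref{e.decay} with $\gamma>\frac12$, and let $\kappa_0=\min\{\frac\gamma2,\frac{2\gamma-1}3\}$. For almost every orbit of the localized system, $I(t)$ has a limit $I_\infty$, and $|I(t)-I_\infty|=O(t^{-\kappa})$ for all $\kappa<\kappa_0$. Moreover, $\int_X\osc_{[T,\infty)}I\to0$ as $T\to\infty$.
\end{prop}

\begin{proof}
We have $m(J_j)\lesssim2^{-j\gamma}$, so Theorem~\ref{t.osc} yields $\int_X\osc_{J_j}I\lesssim2^{-j\kappa_0}$. Summing over $j$ gives the last assertion. It also shows that $\sum_j2^{j\kappa}\osc_{J_j}I$ is finite almost everywhere for each $\kappa<\kappa_0$, which gives the others.
\end{proof}

\section{Orbits With Prescribed Asymptotics}\label{sec.5}

In this section we assume \eqref{e.decay} with $\gamma\in(2,3]$, so that $\eps\in L^1$. Define the Borel set
\[
S_B=\Big\{I\in B:\sum_{j\ge0}2^jM_{J_j}(I)=\infty\Big\}.
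\]

\begin{lemma}\label{l.dim}
The Hausdorff dimension of $S_B$ is at most $d+2-\gamma$.
\end{lemma}

\begin{proof}
Otherwise choose $D$ with $d+2-\gamma<D<\dim_{\mathrm H}S_B$. By Frostman's lemma \cite[Theorem~8.8]{Ma}, $S_B$ carries a nonzero $D$-dimensional measure $\nu$. Theorem~\ref{t.wkb} and the Cauchy--Schwarz inequality give
\[
\int\sum_j2^jM_{J_j}\,d\nu\lesssim\sum_j2^{j(2+d-D-\gamma)/2}<\infty.
\]
This is impossible, as the integrand is infinite on $S_B$.
\end{proof}

\begin{prop}\label{p.persist}
If $I_*$ is an interior point of $B$ and $I_*\notin S_B$, then the torus $\{I_*\}\times\T^d$ persists for the localized system.
\end{prop}

\begin{proof}
Write $\omega_*=\omega(I_*)$, and for $t\ge1$ let
\[
\mu(t)=\sum_{j:\,2^{j+1}>t}M_{J_j}(I_*).
\]
Then $\mu\in L^1(1,\infty)$, and $M_{[t,t']}(I_*)\le\mu(t)$ for all $t'>t$. Given $\theta_*$, we look for an orbit of the form $\theta=\theta_*+t\omega_*+\phi$, $I=I_*+u$.

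Consider the Banach space of absolutely continuous functions $z=(\phi,u)$ on $[T,\infty)$ that vanish at infinity and have finite norm $\|z\|=\int_T^\infty|\dot z|$. Note that $\sup|z|\le\|z\|$. Let $\rho=\dist(I_*,\partial B)\le1$. For $\|z\|\le\rho$ define $\tilde z=(\tilde\phi,\tilde u)$ by
\[
\tilde u(t)=\int_t^\infty\partial_\theta f\,ds,\qquad
\tilde\phi(t)=-\int_t^\infty\big(\omega(I_*+\tilde u(s))-\omega_*+\partial_If\big)\,ds,
\]
where the derivatives of $f$ are evaluated at $(I_*+u(s),\theta_*+s\omega_*+\phi(s),s)$. For large $T$ we have $|\tilde u|\le\rho$, because $\eps\in L^1$.

Insert \eqref{e.fourier} into the formula for $\tilde u$ and apply \eqref{e.parts}, first with $w=e^{in\cdot z}$ and then with $w=e^{in\cdot z_1}-e^{in\cdot z_2}$. In the second case, $\sup|w|+\Var w\lesssim\langle n\rangle^2\|z_1-z_2\|$. We find
\[
|\tilde u(t)|\lesssim\mu(t),\qquad|\tilde u_1(t)-\tilde u_2(t)|\lesssim\mu(t)\,\|z_1-z_2\|.
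\]
The derivatives $\partial_\theta f$ and $\partial_If$, and their Lipschitz constants, are $O(\eps)$. Consequently,
\[
\|\tilde z\|\lesssim\int_T^\infty(\eps+\mu),\qquad
\|\tilde z_1-\tilde z_2\|\lesssim\|z_1-z_2\|\int_T^\infty(\eps+\mu).
\]
For all large $T$, the map $z\mapsto\tilde z$ is thus a contraction of the ball $\|z\|\le\rho$. Its fixed point is an orbit obeying \eqref{e.asym}.

For uniqueness it suffices to show that every orbit obeying \eqref{e.asym} has $\int^\infty|\dot z|<\infty$, since it is then the fixed point for all large $T$. Put $p_j=2^j\sup_{J_j}|u|$. As $2^jM_{J_j}(I_*)\to0$, \eqref{e.window} gives
\[
2^j\osc_{J_j}I=o(1)(1+p_j).
\]
Since $\phi\to0$ and $\eps\in L^1$, we also have $\int_{J_j}(\omega(I(t))-\omega_*)\,dt\to0$. Because $\omega$ is bi-Lipschitz, this implies
\[
p_j\lesssim o(1)+2^j\osc_{J_j}I.
\]
Hence $p_j\to0$. Using \eqref{e.window} again, we get $\osc_{J_j}I\lesssim M_{J_j}(I_*)$, and so $|u(t)|\lesssim\mu(t)$ for large $t$. Therefore $|\dot z|\lesssim\eps+|u|$ is integrable.
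\end{proof}

\section{Accelerator Modes}\label{sec.6}

We now turn to \eqref{e.wave}. In this section all implicit constants are absolute. The aim is to imitate the standard map
\[
P_0(x,p)=\big(x+p-\tfrac12\sin x,\ p-\tfrac12\sin x\big)
\]
in a uniformly accelerated frame. To keep the force small, we replace each kick by a chirp whose Fourier transform has the same size.

We rely on Moser's twist theorem in the following form \cite{Mo}, \cite[\S\S32--34]{SM}. Suppose a real analytic area-preserving map has an elliptic fixed point whose multipliers are not roots of unity of order at most $4$, and whose first Birkhoff invariant is nonzero. Then every neighborhood of this point contains an invariant circle that surrounds it and that survives, slightly deformed, all sufficiently small real analytic area-preserving perturbations of the map.

\begin{lemma}\label{l.moser}
There are $r,\eta_1\in(0,1)$ with the following property. Let $P$ be holomorphic on the bidisc $|x|,|p|<1$, real and area-preserving for real arguments, and suppose that $|P-P_0|\le\eta_1$ on the bidisc. Then all forward iterates of $[-r,r]^2$ under $P$ lie in $(-1,1)^2$.
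\end{lemma}

\begin{proof}
The linear part $L$ of $P_0$ at the origin has trace $\frac32$. Its eigenvalues $(3\pm i\sqrt7)/4$ are not roots of unity of order at most $4$. The map $P_0$ consists of the time-one map of the Hamiltonian $-\frac1{48}x^4+O(x^6)$, followed by $L$. This Hamiltonian has no cubic term. Hence the first Birkhoff invariant is a nonzero multiple of the mean of $x^4$ over an $L$-invariant ellipse, and it does not vanish.

Take a small invariant circle of $P_0$ from Moser's theorem, and choose $r$ so that it strictly encloses $[-r,r]^2$. If $\eta_1$ is small, $P$ has an invariant circle nearby. The region it bounds is invariant and contains $[-r,r]^2$.
\end{proof}

\begin{prop}\label{p.block}
There is $\eta\in(0,1)$ with the following property. Let $\eta^{-1}\le\sigma\le\eta\tau$, $N\in\N$, $T\ge0$, and $v_0\in\R$. Then there are angles $\vartheta_q$ and a smooth function $a$, supported in $N$ intervals of length $\sigma$ inside $(T,T+N\tau)$, with $|a|\le\tau^{-1}\sigma^{-1/2}$, such that the following holds. If a solution of \eqref{e.wave} satisfies
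\begin{equation}\label{e.trap}
\dist_\T(\theta(T),\vartheta_q)\le r,\qquad|\tau(I(T)-v_0)-2\pi q|\le r
\end{equation}
for some integer $q$ with $2\pi q/\tau\in[\frac13,\frac23]$, then
\begin{equation}\label{e.gain}
I(T+N\tau)\ge I(T)+\frac{\eta N-2}\tau.
\end{equation}
\end{prop}

\begin{proof}
Fix $\chi\in C_c^\infty(0,1)$ with $0\le\chi\le1$ and $\chi=1$ on $[\frac14,\frac34]$. Let $b$ be the $\tau$-periodic function given on $[0,\tau]$ by
\[
b(t)=\frac1{2\tau\sqrt{2\pi\sigma}}\,\chi(t/\sigma)\,e^{-it^2/(2\sigma)}.
\]
Put $\hat b(v)=\int_0^\sigma b(t)e^{ivt}\,dt$. Stationary phase and van der Corput's second derivative test give, uniformly for $v\in[\frac13,\frac23]$,
\begin{equation}\label{e.fresnel}
\tau|\hat b(v)|=\tfrac12+O(\sigma^{-1}),\qquad
\sup_{0\le t\le\sigma}\tau\Big|\int_0^tb(s)e^{ivs}\,ds\Big|\lesssim1.
\end{equation}
With $\alpha=\eta\tau^{-2}$, define
\[
a(T+t)=b(t)\,e^{-i(v_0t+\alpha t^2/2)},\qquad0\le t\le N\tau.
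\]

Let $v=2\pi q/\tau\in[\frac13,\frac23]$, and choose $\vartheta_q$ so that $\hat b(v)e^{i\vartheta_q}=-|\hat b(v)|$. Introduce $x$ and $p$ by
\[
\theta(T+t)=\vartheta_q+(v_0+v)t+\tfrac12\alpha t^2+x(t),\qquad p=\tau\dot x.
\]
Then \eqref{e.wave} becomes
\begin{equation}\label{e.frame}
\dot x=\frac p\tau,\qquad
\dot p=-\frac\eta\tau+\frac\tau{2i}\Big(\beta(t)e^{ix}-\overline{\beta(t)}\,e^{-ix}\Big),
\end{equation}
where $\beta(t)=b(t)e^{i(vt+\vartheta_q)}$. This system is Hamiltonian, $\tau$-periodic in $t$, and holomorphic in $(x,p)$. Let $P$ be its time-$\tau$ map.

Take complex initial values with $|x_0|,|p_0|<1$, and let $\Lambda\le\eta^{-1}$. As long as $t\le\sigma$ and $|p|\le\Lambda$, the variation of $x$ is at most $\Lambda\sigma/\tau\le\Lambda\eta\le1$. Integrating by parts in the equation for $p$ and using \eqref{e.fresnel}, we then get $|p(t)|\le C_1$, with an absolute constant $C_1\ge1$. Take $\Lambda=C_1+1$ and $\eta\le\Lambda^{-1}$. By continuity, $|p|\le C_1$ on all of $[0,\sigma]$, and the variation of $x$ there is $O(\eta)$. The same integration by parts now shows that
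\[
x(\sigma)=x_0+O(\eta),\qquad
p(\sigma)=p_0-\tau|\hat b(v)|\sin x_0+O(\eta)=p_0-\tfrac12\sin x_0+O(\eta).
\]
On $[\sigma,\tau]$ we have $\beta=0$, so $p$ changes by $O(\eta)$ and $x$ changes by $p(\sigma)+O(\eta)$. Thus $P=P_0+O(\eta)$ on the bidisc. We fix $\eta$ so small that Lemma~\ref{l.moser} applies.

Condition \eqref{e.trap} says that $(x(0),p(0))\in[-r,r]^2$, for a suitable lift of $\theta$. Hence $|p(N\tau)|<1$. Since $I(T+t)=v_0+v+\alpha t+p(t)/\tau$, we obtain \eqref{e.gain}.
\end{proof}

\section{Proofs of the Main Theorems}\label{sec.7}

\begin{proof}[Proof of Theorem~\ref{t.main}]
Call an orbit of \eqref{e.ham} \emph{good} if it is confined and its action converges at the rate stated in (i). For compact $Q\subset\U$, let $E_T(Q)$ be the set of states in $Q\times\T^d$ at time $T$ whose orbit is not good. We claim that
\begin{equation}\label{e.ET}
|E_T(Q)|\to0\qquad(T\to\infty).
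\end{equation}

First let $Q=\frac14B$, where $B$ is admissible and has radius $\rho$. Suppose an orbit of the localized system has $I(T)\in Q$ and $\osc_{[T,\infty)}I<\rho/4$. Then its action stays in $\frac12B$, so it is an orbit of \eqref{e.ham} on $[T,\infty)$. Thus \eqref{e.ET} follows from Proposition~\ref{p.local} and Markov's inequality. Since $\det h''\ne0$ almost everywhere, a general $Q$ is covered by finitely many such balls $\frac14B$, up to a set of arbitrarily small measure. This proves \eqref{e.ET}, and with it (ii).

For (i), consider the initial states whose action remains in $Q$ forever, but whose orbit is not good. For every large $T$, the flow maps this set into $E_T(Q)$ and preserves its measure. By \eqref{e.ET} it is a null set. Now exhaust $\U$ by compact sets.
\end{proof}

\begin{remark}\label{r.adiabatic}
Theorem~\ref{t.main} remains true if $h=h(I,t)$ depends measurably on time, provided that on compact subsets of $\U$ it is bounded in $C^4$ and $\partial_I^2h$ is definite of a fixed sign, both uniformly in $t$.

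To see this, replace $t\omega(I)$ by $\Theta(I,t)=\int_0^t\partial_Ih(I,s)\,ds$ in Section~\ref{sec.2}. Lemma~\ref{l.window} is unaffected. For a fixed smooth cutoff $\chi\ge1_B$, two integrations by parts in the direction of $k$ give
\[
\Big|\int\chi(I)\,e^{ik\cdot(\Theta(I,t)-\Theta(I,t'))}\,dI\Big|\lesssim(1+|t-t'|)^{-2}.
\]
By Schur's test, $\int_B|\int_Jc_n(t)e^{ik\cdot\Theta(I,t)}dt|^2\,dI\lesssim\int_J|c_n|^2$. Now bisect $J$ down to length at most $1$. Any subinterval of $J$ consists of at most two intervals from each generation and two fragments of length at most $1$. The Cauchy--Schwarz inequality then yields \eqref{e.wkb} for Lebesgue measure, with an extra factor $\log^2(2+|J|)$. This factor carries over to \eqref{e.osc} and does not affect Proposition~\ref{p.local}.

A Hamiltonian with one degree of freedom and a varying parameter $\lambda(t)$ takes the form $h(I,\lambda)+\dot\lambda\,g(I,\theta,\lambda)$ in the action-angle variables of the frozen system. Suppose that $h$ and $g$ are smooth, that $\partial_I^2h\neq0$, and that $\lambda$ stays in a compact interval. If $\dot\lambda=O(t^{-\delta})$ with $\delta>\frac34$, it follows that the adiabatic invariant $I$ converges along almost every confined orbit, even if $\lambda(t)$ has no limit.
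\end{remark}

\begin{proof}[Proof of Theorem~\ref{t.sharp}]
Fix $c\in(0,1)$. By a \emph{block} we mean a function from Proposition~\ref{p.block} with $\tau$ a large integer, $N=\lfloor c\tau\rfloor$, and $T=N\tau$. For large $\tau$, the gain in \eqref{e.gain} is at least $g=c\eta/2$, and $1+t\le3c\tau^2$ on the support of the block. The function $a$ will be a sum of consecutive blocks with disjoint supports, the $j$-th one having $\tau\ge2^j$.

For the first assertion, take $\sigma=\eta\tau$. Then
\[
|a(t)|\le\eta^{-1/2}\tau^{-3/2}\le\eta^{-1/2}(3c)^{3/4}(1+t)^{-3/4},
\]
which is the required bound if $c$ is small. For the second assertion, take $\sigma=\eta^{-1}$. Then each block has $\int|a|^p\le\eta^{-1}\tau^{1-p}$, so $a\in L^p$ for all $p>1$. The rest of the argument is the same in both cases.

Suppose $a$ has been defined up to time $T_0$. Let $A$ be a set of orbits of positive measure with $|I(T_0)|\le R$, where $R\in\N$. We claim that one further block raises the action by at least $g$ on a subset of $A$ of measure at least $\rho|A|$, where $\rho=r^2/(12\pi^2R)$.

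Choose $v_0$ so that at time $T_0$ the strip $\T\times[v_0+\frac13,v_0+\frac23]$ contains at least the fraction $1/(6R)$ of $A$. Put $a=0$ on $[T_0,T]$. A state $(\theta,I)$ at time $T_0$ leads to \eqref{e.trap} precisely when
\[
|\tau(I-v_0)-2\pi q|\le r,\qquad\dist_\T\big(\theta+(T-T_0)I,\vartheta_q\big)\le r.
\]
The first condition selects intervals of length $2r/\tau$, spaced $2\pi/\tau$ apart. Since $(T-T_0)/\tau\to\infty$, the second selects the fraction $r/\pi+o(1)$ of each of them, uniformly in $\theta$ and $q$. As $\tau\to\infty$, the indicator function of these states therefore converges weakly to $(r/\pi)^2$ on the strip. The claim follows by taking $\tau$ large.

Fix an integer $n>2R/g$ and apply the claim $n$ times. Each time, apply it to those orbits that were raised at all previous steps and still have $|I|\le R$. The action is constant between blocks, and no orbit can be raised $n$ times in succession without leaving $[-R,R]$. So after $n$ blocks, at least the fraction $\rho^n$ of $A$ has left $[-R,R]$ at some time.

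Finally, run through a sequence in which every $R\in\N$ occurs infinitely often. At each stage, carry out the preceding step with $A$ the set of orbits that have obeyed $|I|\le R$ up to the current time, unless this set is null. It has finite measure, and the step multiplies that measure by at most $1-\rho^n$, a factor depending only on $R$ and $c$. Hence for every $R$, the orbits with $\sup_t|I(t)|\le R$ form a null set.
\end{proof}

\begin{remark}
Theorem~\ref{t.sharp} shows that part (ii) of Theorem~\ref{t.main} fails for $\delta=\frac34$ and for $L^p$ perturbations. Part (i) fails as well. Multiply $f$ by a smooth function of $I$ that equals $1$ on $[-1,1]$ and is supported in $[-2,2]$. All orbits in $[-2,2]\times\T$ are then confined, and they have total measure $8\pi$. Those whose action converges to a point of $(-1,1)$ eventually solve \eqref{e.wave}, so they form a null set. By Liouville's theorem and Fatou's lemma, those whose action converges to any other point have measure at most $4\pi$. For the remaining orbits the action has no limit.
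\end{remark}

\begin{proof}[Proof of Theorem~\ref{t.tori}]
Cover $\U$ by the interiors of countably many balls $\frac12B$ with $B$ admissible, and let $S$ be the union of the corresponding sets $S_B$. By Lemma~\ref{l.dim}, $\dim_{\mathrm H}S\le d+2-\gamma$. If $I(t)$ tends to an interior point of $\frac12B$, then for large $t$ the original and the localized equations agree along the orbit. So persistence for $I_*\notin S$ follows from Proposition~\ref{p.persist}.

Since $\gamma>2$, Theorem~\ref{t.main} applies with some $\kappa>1$. For almost every confined orbit, $\dot\theta-\omega(I_\infty)=O(t^{-\kappa}+\eps(t))$ is therefore integrable, and \eqref{e.asym} holds with $I_*=I_\infty$. For open $O\subset\U$, Liouville's theorem and Fatou's lemma show that the orbits with $I_\infty\in O$ have measure at most $(2\pi)^d|O|$. As $S$ is a null set, $I_\infty\notin S$ almost everywhere.
\end{proof}

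\begin{proof}[Proof of Theorem~\ref{t.torisharp}]
Fix $\chi\in C_c^\infty(0,1)$ with $\chi\ge0$ and $\int\chi=1$. Then $|\int\chi(t)e^{ivt}dt|\ge\frac12$ for $|v|\le1$. Let $n_j=4^{j!}$, let $N_j$ be a nondecreasing sequence of positive integers, and put $T_j=2\pi n_jN_j$, so that $T_{j+1}\ge4T_j$. Define $a=\sum_{j\ge1}a_j$, where
\[
a_j(t)=\frac1{T_jN_j}\sum_{q=0}^{N_j-1}\chi(t-T_j-2\pi n_jq).
\]
The function $a_j$ is supported in $[T_j,2T_j]$, and
\begin{equation}\label{e.aj}
\int|a_j|=\frac1{T_j},\qquad\int(1+t)^\gamma|a_j|^2\,dt\lesssim n_j^{\gamma-2}N_j^{\gamma-3}.
\end{equation}
Put $\hat a_j(v)=\int a_j(t)e^{ivt}\,dt$, and let $|v|\le1$. Suppose that $N_j=1$ or that
\begin{equation}\label{e.res}
\dist(v,n_j^{-1}\Z)\le\frac1{6n_jN_j}.
\end{equation}
Then the $N_j$ terms of $\hat a_j(v)$ have arguments in an arc of length $\pi/3$, and hence $T_j|\hat a_j(v)|\ge\frac14$.

Now assume that an orbit obeys \eqref{e.asym} with $I_*=v$. The force vanishes on $[\frac12T_j,T_j]$ and on $[2T_j,3T_j]$, so $I$ is constant on each of these intervals. Since $\theta(t)-vt$ converges, both constants equal $v+o(1/T_j)$. On the other hand, \eqref{e.wave} and \eqref{e.aj} give
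\[
I(2T_j)-I(T_j)=\Im\big(\hat a_j(v)e^{i\theta_*}\big)+o(1/T_j).
\]
Thus $\Im(T_j\hat a_j(v)e^{i\theta_*})\to0$. If $T_j|\hat a_j(v)|\ge\frac14$ for all large $j$, this is possible for at most two values of $\theta_*$, and the torus does not persist.

The choice $N_j=1$ proves the second assertion, because \eqref{e.aj} is then summable for every $\gamma<2$.

For $\gamma\in(2,3)$, take $N_j=\lceil(j^2n_j^{\gamma-2})^{1/(3-\gamma)}\rceil$. Then \eqref{e.decay} follows from \eqref{e.aj}. If $0<s<3-\gamma$, the right-hand side of \eqref{e.res} exceeds $n_j^{-1/s}$ for large $j$. We also have $n_{j+1}\ge\max\{n_j^j,4n_j^{1/s}\}$ for large $j$. Under this growth condition, the set of $v\in[0,1]$ with $\dist(v,n_j^{-1}\Z)\le\frac12n_j^{-1/s}$ for all large $j$ has Hausdorff dimension $s$ \cite[Example~4.7]{Fa}. Letting $s\uparrow3-\gamma$, we see that the tori fail to persist on a set of dimension at least $3-\gamma$. Equality holds by Theorem~\ref{t.tori}.
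\end{proof}

\end{document}
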